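\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bfP}{\mathbf P}
\newcommand{\muT}{\mu_{\mathbb T}}
\newcommand{\EE}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\BB}{\mathcal B}
\newcommand{\FF}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathfrak M}
\newcommand{\bb}{\mathfrak b}
\newcommand{\en}{\mathsf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
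\title{Random Field Induced Order up to the Critical Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\footnotesize
\textbf{Abstract:} We study the $XY$ model on $\Z^d$, $d\ge3$, in a Gaussian random field of strength $\eps$ along the $Y$ axis. We prove that at every temperature below the critical temperature of the pure model, a weak enough field produces order along the $X$ axis, with magnetization close to the pure one. The threshold for $\eps$ is uniform down to zero temperature. Order was previously known for $d=2,3$, at temperatures of order $\eps^2$ up to logarithms. The proof uses two new facts about the pure model: a Harnack inequality for the effect of boundary conditions, and the absence of first order transitions in the ordered phase.
\end{quote}

\section{Introduction}

A random field acting along one axis can make a system with continuous symmetry order in the perpendicular direction. The basic example is the RFO(2) model. Its spins $\sigma_x$, $x\in\Z^d$, lie in $\mathbb S^1$, and its disorder $(\alpha_x)$ is a family of i.i.d.\ standard Gaussians with law $\bP$. For a finite set $\Lambda$ and a boundary condition $\sigma^0$, let
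\[
-\mathcal H_\Lambda(\sigma|\sigma^0)=\sum_{\la xy\ra\cap\Lambda\ne\varnothing}\sigma_x\cdot\sigma_y+\eps\sum_{x\in\Lambda}\alpha_x\,e_2\cdot\sigma_x,\qquad \sigma=\sigma^0\text{ off }\Lambda .
\]
The Gibbs measure $\mu_\Lambda^{\sigma^0}$ has density proportional to $e^{-\beta\mathcal H_\Lambda}$. We ask for which $(\beta,\eps)$ it is magnetized along $e_1$. Three lines of earlier work bear on this question.

\begin{itemize}
\item \textbf{The Pure Model.} Let $\eps=0$, and let $m(\beta)$ be the infinite volume magnetization with boundary condition $e_1$. For $d\ge3$ the threshold $\beta_c=\inf\{\beta:m(\beta)>0\}$ is finite \cite{FSS}. Fr\"ohlich and Pfister \cite{FP} classified the translation invariant Gibbs states at those $\beta$ where the free energy is differentiable. This leaves out an at most countable set of temperatures.

\item \textbf{The Random Field Ising Model.} For $d\ge3$, order survives a weak field at low temperature \cite{Imb,BK}. Ding and Zhuang \cite{DZ} gave a short proof based on concentration of the free energy. Ding, Liu and Xia \cite{DLX} then reached every temperature below the pure critical one.

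\item \textbf{The RFO(2) Model.} Perpendicular order was predicted in \cite{Ah} and, in two dimensions, in \cite{MP}. Crawford proved it for Kac interactions \cite{Cr11} and then for the nearest neighbor model on $\Z^3$ \cite{Cr14}. Crawford and Ruszel \cite{CR} treated $\Z^2$. Both nearest neighbor results need $\beta\ge\eps^{-2}$, up to powers of $|\log\eps|$. The letter \cite{Cr13} leaves open the case $d\ge4$, boundary conditions with a small $e_1$ component, and whether the transition temperature can be independent of $\eps$.
\end{itemize}
We settle these three questions for the RFO(2) model in dimensions $d\ge3$.

\subsection{Main Result}
Set
\[
L=\lceil\eps^{-1}\rceil,\qquad Q_z=z+\{0,\dots,L-1\}^d,\qquad M_z=L^{-d}\sum_{x\in Q_z}\sigma_x .
\]

\begin{theorem}\label{T:main}
Let $d\ge3$, $\beta_1>\beta_c$ and $\xi\in(0,1)$. There are $\eps_0,c>0$ such that the following holds for all $\beta\ge\beta_1$, $\eps\in(0,\eps_0]$ and $\delta_0>0$, with some $r_0=r_0(\beta,\eps,\delta_0)<\infty$. If $\Lambda$ is finite, $\sigma^0_x\cdot e_1\ge\delta_0$ for all $x$, and $\dist(z,\Lambda^c)\ge r_0$, then
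\[
\bP\Big(\big\|\mu_\Lambda^{\sigma^0}(M_z)-m(\beta)e_1\big\|_2>\xi\Big)\le\exp(-c\,\eps^{2-d}).
\]
\end{theorem}

\begin{corollary}\label{C:as}
For such $\beta,\eps$ and almost every $\alpha$, there is an infinite volume Gibbs state $\mu_\alpha$ with $\|\mu_\alpha(M_z)-m(\beta)e_1\|_2\le\xi$ for all $z\in L\Z^d$ outside a set of density at most $\exp(-c\,\eps^{2-d})$. If $\xi<m(\beta)$, the symmetry $e_1\mapsto-e_1$ is therefore almost surely broken.
\end{corollary}

The threshold $\beta_c$ cannot be lowered. In the pure model no boundary condition gives a larger magnetization than $e_1$ \cite{MMP}. Conditioning outside a large fixed cube then shows that, for $\beta<\beta_c$, the bulk magnetization tends to $0$ with $\eps$.

The theorem of \cite{Cr14} has an exceptional set that does not depend on the volume. Our finite volume statement is a bound in probability, and the almost sure statement concerns infinite volume. The proof gives no explicit $\eps_0$. It does not cover $d=2$, where the prediction of \cite{MP} that the transition temperature stays positive as $\eps\to0$ remains open.

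To reach every $\beta>\beta_c$ we need the following result, which to our knowledge is new. Its Ising counterpart is due to Bodineau \cite{Bod} and Raoufi \cite{Rao}, by other methods.

\begin{theorem}\label{T:pure}
For $d\ge3$, the free energy of the pure $XY$ model is continuously differentiable on $(\beta_c,\infty)$.
\end{theorem}

\subsection{Heuristics and Plan of the Paper}
Write $\sigma_x=(u_x,v_x)$. To second order, the field lowers the free energy by $\frac12\beta\eps^2\Var(v_0)$ per site. This variance is largest when the magnetization is along $\pm e_1$. So the field should act like an anisotropy $\kappa v_x^2$ with $\kappa\asymp\eps^2$. This effect, and the length scale $L$ that goes with it, are the basis of \cite{Cr14}.

A domain wall across a block costs about $\beta L^{d-2}$. At fixed $\beta$ this is far below the entropy of the block, and far below the cost $\beta L^{d-1}$ of cutting the block out. We therefore do no surgery on configurations. Instead we show that, if the boundary condition is ferromagnetic in $u$, its effect on the law of $v$ in the middle of a cube of side $n$ is at most a factor $e^{C\beta n^{d-2}}$ (Theorem \ref{T:H}). This Harnack inequality combines Chayes' monotonicity for the moduli $|u_x|$ \cite{Ch} (see also \cite{DF}) with a spin wave rotation as in \cite{Pf,FP}. It makes Gaussian domination available locally. A Gaussian interpolation in the style of \cite{GT} then replaces the field by the anisotropy, and concentration is used as in \cite{DZ}. Finally, the signs of $u$ form an Ising ferromagnet given $v$, and we coarse-grain its random cluster representation in the manner of \cite{Pis}.

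Section \ref{S:prelim} fixes notation. Section \ref{S:main} defines bad blocks, states the Peierls estimate and deduces Theorem \ref{T:main}. Section \ref{S:pure} treats the pure model, Section \ref{S:H} the Harnack inequality, and Section \ref{S:rand} the disorder. The Peierls estimate is proved in Section \ref{S:Peierls}.

\section{Preliminaries}\label{S:prelim}

We write $\sigma_x=(u_x,v_x)=(\cos\theta_x,\sin\theta_x)$ and $u_x=s_xa_x$, $v_x=t_xb_x$. Here $s_x,t_x$ are signs and $(a_x,b_x)=(\cos\varphi_x,\sin\varphi_x)$ with $\varphi_x\in[0,\pi/2]$. A function of $\varphi$ is \emph{increasing} if it is nondecreasing in each $a_x$.

For a cube $Q$ of side $n$ and an odd integer $k$, let $kQ$ be the concentric cube of side $kn$. We write $f(Q)$ for the average of $f$ over $Q$, and $\EE_Q(f)=\sum_{e\subset Q}(\nabla_ef)^2$. Let $\Delta$ be the lattice Laplacian and $\Delta_Q$ the Neumann Laplacian of $Q$. Put $P=1+\Delta/4d$ and $P_Q=1+\Delta_Q/4d$. The eigenvalues $\lambda_j$ of $-\Delta_Q$ are $4\sum_i\sin^2(\pi k_i/2n)$ with $0\le k_i<n$. Hence, with $p_j=1-\lambda_j/4d\in[0,1]$, for $R\ge0$ and $N\ge1$,
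\begin{equation}\label{E:spec}
\sum_{\lambda_j>0}\frac{p_j^{2R}}{\lambda_j}\le\frac{C|Q|}{(1+R)^{d/2-1}},\quad \sum_jp_j^{2R}\le1+\frac{C|Q|}{(1+R)^{d/2}},\quad \#\Big\{j:\lambda_j\le\frac{N^2}{n^2}\Big\}\le CN^d .
\end{equation}
The pure measure in $Q$ with constant boundary condition $w$ is $\la\cdot\ra_Q^w$. The pure measure on the torus of side $20L$ is $\muT$. We use four standard tools.

\emph{The entropy inequality.} With $H$ the relative entropy, $\nu(F)\le H(\nu|\mu)+\log\mu(e^F)$.

\emph{Griffiths' inequalities.} In an Ising ferromagnet, products of spins have nonnegative means and covariances. If the couplings satisfy $|J'|\le J$, then $|\la s_xs_y\ra_{J'}|\le\la s_xs_y\ra_J$.

\emph{Bonds} \cite{Gr}. Suppose $\sigma^0\cdot e_1\ge0$. Given $\sigma$, open each edge $xy$ meeting $\Lambda$ with probability $1-e^{-2\beta(u_xu_y)_+}$, and call the result $\omega$. Given $v$, it is the wired FK--Ising model with couplings $\beta a_xa_y$. This model increases stochastically with the couplings and the wiring. Given $(v,\omega)$, the cluster of $\Lambda^c$ has sign $s=+1$ and the other clusters have independent fair signs.

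\emph{Gaussian domination} \cite{FSS}. For every $\mathbb R^2$-valued edge function $f$,
\begin{equation}\label{E:GD}
\muT\big(e^{\beta(f,\nabla\sigma)}\big)\le e^{\beta\|f\|^2/2}.
\end{equation}
Let $(f^j)$ be orthonormal and $\rho_j\in[0,1]$. Averaging \eqref{E:GD} over $f=\sum X_jf^j$, with independent Gaussians $X_j$ of variance $\rho_j/2\beta$, gives
\begin{equation}\label{E:GD2}
\muT\Big(\exp\Big\{\frac\beta4\sum_j\rho_j(f^j,\nabla\sigma)^2\Big\}\Big)\le\exp\Big\{\frac12\sum_j\rho_j\Big\}.
\end{equation}

\smallskip\noindent\textbf{Conventions.} We fix $\beta_*\in(\beta_c,\infty]$ and work with $(\beta,\eps)$ \emph{near} $(\beta_*,0)$. The neighborhood may depend on all fixed parameters, but never on $\Lambda$, $\sigma^0$ or a set of blocks. The symbol $o(1)$ refers to the limit $(\beta,\eps)\to(\beta_*,0)$. Let $\mu^+_\beta$ be the pure infinite volume state with boundary condition $e_1$, and let $q(\beta)=\mu_\beta^+(v_0^2)$. Put
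\[
m=m(\beta_*),\qquad q=q(\beta_*),\qquad m_2=1-2q=\mu^+_{\beta_*}(\cos2\theta_0).
\]
Let $\la\cdot\ra_\psi$ be $\mu^+_{\beta_*}$ rotated by the angle $\psi$. For $\beta_*=\infty$ this is the point mass on a constant configuration, so $m=m_2=1$ and $q=0$. Constants $C$ depend only on $d$ and $\beta_*$ unless they carry a subscript. Constants $c>0$ may depend on all fixed parameters.

\section{The Peierls Estimate and Proof of Theorem \ref{T:main}}\label{S:main}

Fix $\Lambda$ and $\sigma^0$ with $\sigma^0\cdot e_1\ge0$. Write $\mu=\mu_\Lambda^{\sigma^0}$, and let $\bfP$ be the joint law of $(\alpha,\sigma,\omega)$. A \emph{block} is a cube $Q_z$ with $z\in L\Z^d$, and we identify it with $z$. It is \emph{deep} if $\dist(Q_z,\Lambda^c)\ge L^2$. The \emph{mass} of a set $\mathcal C$ in a cube $Q$ is $|Q|^{-1}\sum_{x\in\mathcal C\cap Q}a_x$. For $\xi,\eta>0$ let $\FF_z=\{v^2(3Q_z)\le q+\eta\}$, and define
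\begin{align*}
\BB_z^1&=\FF_z^c,\\
\BB_z^2&=\FF_z\cap\{\text{no cluster of $\omega|_{15Q_z}$ has mass at least $m-\xi$ in $3Q_z$}\},\\
\BB_z^3&=\{\|M_z\|_2>m+\xi\}.
\end{align*}

\begin{lemma}[The Peierls Estimate]\label{L:P}
For every small $\xi>0$ there are $\eta,c>0$ such that, near $(\beta_*,0)$, for every finite set $A$ of deep blocks and $i=1,2,3$,
\begin{equation}\label{E:P}
\bfP\Big(\bigcap_{z\in A}\BB_z^i\Big)\le\exp(-cL^{d-2}|A|).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T:main}]
The interval $[\beta_1,\infty]$ is compact, and $m(\beta)$ is continuous on it by Lemma \ref{L:states}. So it suffices to work near $(\beta_*,0)$ with $m$ in place of $m(\beta)$. We may take $z=0$ and $\xi$ small.

\emph{Step 1: good blocks.} Let $\BB^4_z$ be the event that one or two clusters of $\omega$ have total mass greater than $m+\xi$ in $Q_z$. On this event, $\BB_z^3$ has conditional probability at least $1/8$ given $(v,\omega)$. If $\BB_z^4$ holds for all $z\in A$, then with conditional probability at least $1/16$ the event $\BB^3_z$ holds for at least $|A|/16$ of them. So \eqref{E:P} holds for $i=4$ too, with a smaller $c$.

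Call $z$ \emph{inner} if all blocks in $3Q_z$ are deep. A \emph{rim} block is an inner block adjacent to a block that is not inner. For a rim block, let $T_z$ consist of the edges of $Q_z$ and a shortest path from $Q_z$ to $\Lambda^c$. Let $\BB^5_z$ be the event that $a_x<\gamma$ at some vertex $x\in\Lambda$ of $T_z$. Given $\alpha$ and the other spins, $a_x<\gamma$ has probability at most $\gamma e^{4d\beta+2\beta\eps|\alpha_x|}$. The size and the overlaps of the sets $T_z$ are bounded in terms of $L$. Hence \eqref{E:P} holds for $i=5$ and sets of rim blocks, if $\gamma=\gamma(\beta,\eps)$ is small.

An inner block $z$ is \emph{good} if $\BB^1_z$ and $\BB^2_z$ fail, $\BB^4_{z'}$ fails for all blocks $z'$ in $3Q_z$, and, if $z$ is a rim block, $\BB_z^5$ fails. By the pigeonhole principle, any $j$ given inner blocks all fail to be good with probability at most $e^{-cL^{d-2}j}$.

If $z$ is good, some cluster $\mathcal C_z$ of $\omega$ has mass at least $m-\xi$ in $3Q_z$, and at most $m+\xi$ in each block of $3Q_z$. So it has mass at least $m-2\cdot3^d\xi$ in each of these blocks. This exceeds $(m+\xi)/2$. Hence $\mathcal C_z=\mathcal C_{z'}$ for adjacent good blocks.

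\emph{Step 2: reaching the rim.} Fix $k$. Suppose that $0$ is good and that its component of good blocks contains fewer than $k$ rim blocks. The external boundary of this component is $*$-connected \cite{Ti} and surrounds $0$. At most $2dk$ of its blocks are not inner, and the others are not good. If one of them is not inner, the boundary has at least $4dk$ blocks, provided $r_0$ is large in terms of $k$ and $L$. So at least half of its blocks are inner and not good. There are at most $C^j$ possible boundaries of size $j$. Summing over $j$, we find that with probability at least $1-e^{-cL^{d-2}}$ the block $0$ is good and $\mathcal C_0$ meets at least $k$ good rim blocks.

\emph{Step 3: attaching to $\Lambda^c$.} Split the rim blocks into $C_L$ classes, so that the sets $T_z$ in each class are vertex disjoint. Fix a class and a site $x_0\in Q_0$, and condition on $v$. Let $\mathcal A$ be the event that $x_0\not\leftrightarrow\Lambda^c$, although the cluster of $x_0$ meets at least $k/C_L$ blocks $z$ of the class for which $\BB^5_z$ fails. For $\omega\in\mathcal A$ and such a $z$, the weight of $\omega\cup T_z$ is at least $c_1$ times that of $\omega$. Here $c_1>0$ depends only on $\beta,\eps,\delta_0$.

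The configuration $\omega\cup T_z$ determines $z$. Indeed, suppose $\omega\cup T_z=\tilde\omega\cup T_{z'}$ with $z\ne z'$ and $\omega,\tilde\omega\in\mathcal A$. Then $T_{z'}$ is open in $\omega$, so an $\omega$-open path from $x_0$ to $T_z$ avoids $T_{z'}$. This path and $T_z$ are open in $\tilde\omega$, which contradicts $\tilde\omega\in\mathcal A$. It follows that $\mathcal A$ has conditional probability at most $2^{\max|T_z|}C_L/(c_1k)$. Sum over $x_0$ and the classes, and take $k$ large. With probability at least $1-e^{-cL^{d-2}}$, the cluster $\mathcal C_0$ is then the cluster of $\Lambda^c$.

\emph{Step 4.} The magnetization $\mu(M_0)\cdot e_1$ is the expected mass in $Q_0$ of the cluster of $\Lambda^c$. By Markov's inequality, Steps 1--3 and \eqref{E:P} for $i=3$, with $\bP$-probability at least $1-e^{-cL^{d-2}}$ we have
\[
\mu(M_0)\cdot e_1\ge m-C\xi,\qquad\|\mu(M_0)\|_2\le m+2\xi .
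\]
Then $\|\mu(M_0)-me_1\|_2^2\le C\xi$. Since $\xi$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:as}]
Let $\Lambda$ be a large cube. Shift the pair $(\alpha,\mu_\Lambda^{e_1})$ by a uniform point of $L\Z^d$ in the middle half of $\Lambda$, and take a weak limit point of its law as $\Lambda\uparrow\Z^d$. This gives an $L\Z^d$-stationary law on pairs consisting of a disorder and a Gibbs state for it. Under this law the block $0$ is exceptional with probability at most $\exp(-c\eps^{2-d})$. Some ergodic component obeys the same bound and, since $\bP$ is ergodic, has first marginal $\bP$. Now apply the ergodic theorem.
\end{proof}

\section{The Pure Model}\label{S:pure}

We start from an inequality of Ginibre type \cite{Gi,Du}.

\begin{lemma}\label{L:cone}
Take two independent finite $XY$ ferromagnets $\sigma,\sigma'$ with the same couplings. Suppose their site dependent fields satisfy $h\cdot e_1\ge h'\cdot e_1\ge0$ and $h'\cdot e_2\ge h\cdot e_2\ge0$. Then every monomial in the variables
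\[
X^1_x=u_x+u'_x,\quad X^2_x=u_x-u'_x,\quad X^3_x=v_x+v'_x,\quad X^4_x=v'_x-v_x
\]
has nonnegative expectation.
\end{lemma}
\begin{proof}
The joint weight is a power series in these variables with nonnegative coefficients. With $\theta=\phi-\phi'$ and $\theta'=\phi+\phi'$, the variables at one site are twice $\cos\phi\cos\phi'$, $\sin\phi\sin\phi'$, $\sin\phi\cos\phi'$ and $\cos\phi\sin\phi'$. A product of these has integral zero unless it is a square.
\end{proof}

We have $1-uu'=\frac12(X^2)^2+\frac14(X^3)^2+\frac14(X^4)^2$. So in the setting of the lemma,
\begin{equation}\label{E:Leb}
\la u_x-u'_x\ra\ge0,\qquad\la v'_xv'_y-v_xv_y\ra\ge0,\qquad\la(u_x-u'_x)(1-u_yu'_y)\ra\ge0 .
\end{equation}
The last inequality is an analog of one of Lebowitz \cite{Le} for Ising spins.

\begin{proof}[Proof of Theorem \ref{T:pure}]
Let $p(\beta,h)$ be the pressure for the weight $\exp(\beta\sum\sigma_x\cdot\sigma_y+h\sum u_x)$. For $h\ge0$ let $\mu^+_{\beta,h}$ be the state with boundary condition $e_1$. Let $\en(\beta,h)$ and $m(\beta,h)$ be its values of $\sum\sigma_x\cdot\sigma_y$ and $\sum u_x$ per site. They form a subgradient of the convex function $p$. By Ginibre's inequalities they are nondecreasing and right continuous in $\beta$ and $h$. It suffices to show that $\en(\cdot,0)$ is left continuous at each $\beta>\beta_c$.

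Fix $\beta_0\in(\beta_c,\beta)$ and $y>0$. Let $\nu$ be a limit point of $\mu^+_{\beta-\delta,y\delta}$ as $\delta\downarrow0$. Call its energy and magnetization $\en'$ and $m'$, and note that $m'\ge m(\beta_0)>0$. We claim that
\begin{equation}\label{E:lip}
m'\le m(\beta),\qquad \en(\beta,0)-\en'\le\frac{2d}{m(\beta_0)}\,(m(\beta)-m').
\end{equation}
Fix a cube $Q$. Take a finite volume approximation of $\mu^+_{\beta-\delta,y\delta}$, and reset the parameters to $(\beta,0)$ on the sites and edges meeting $Q$. This changes expectations by at most $C_{Q,y}\delta$. Use the result as the primed system in \eqref{E:Leb}. For the unprimed system, add a field along $e_1$ off $Q$ and send it to infinity; this gives $\la\cdot\ra_Q^{e_1}$. Now let the volume grow, then $\delta\downarrow0$, then $Q\uparrow\Z^d$. For neighbors $x,x'$ we obtain $m'\le m(\beta)$, $\mu_\beta^+(v_xv_{x'})\le\nu(v_xv_{x'})$ and
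\[
m'\big(\mu^+_\beta(u_xu_{x'})-\nu(u_xu_{x'})\big)\le(m(\beta)-m')\big(1+\nu(u_xu_{x'})\big).
\]
This proves \eqref{E:lip}.

Monotonicity of subgradients between $(\beta-\delta,y\delta)$ and $(\beta,0)$ gives
\[
y\,(m(\beta)-m')\le\en(\beta,0)-\en'.
\]
With \eqref{E:lip}, this forces $m'=m(\beta)$ when $y>2d/m(\beta_0)$.

By the Lee--Yang theorem \cite{LS}, the free partition function vanishes only for imaginary $h$. It is even and of exponential type, so its logarithmic derivative is a sum of terms $2h/(h^2+r^2)$ with $r$ real. Hence $y\mapsto m(\beta-\delta,y\delta)$ extends analytically to $\operatorname{Re}y>0$, with nonnegative real part. These functions are bounded by $1$ on the positive axis, so they form a normal family. By Vitali's theorem they converge to $m(\beta)$ for \emph{every} $y>0$. Then \eqref{E:lip} gives $\en'\ge\en(\beta,0)$ for every $y>0$.

Finally, monotonicity of subgradients between $(\beta-\delta,y\delta)$ and $(\beta-\delta/2,0)$ gives
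\[
\en(\beta-\delta,y\delta)\le\en(\beta-\delta/2,0)+2y .
\]
Thus $\en(\beta,0)\le\en(\beta-,0)+2y$. Let $y\downarrow0$.
\end{proof}

\begin{lemma}\label{L:states}
For $\beta>\beta_c$, the state $\mu_\beta^+$ is ergodic, and every translation invariant Gibbs state is a mixture of its rotations. The functions $m(\beta)$ and $q(\beta)$ are continuous on $(\beta_c,\infty]$.
\end{lemma}
\begin{proof}
Fr\"ohlich and Pfister \cite{FP} prove the first sentence wherever the free energy is continuously differentiable, so Theorem \ref{T:pure} applies. The limit $\bar\mu_\beta$ of the torus measures is then the unique Gibbs state invariant under translations and rotations. In particular it is continuous in $\beta$. The infrared bound \cite{FSS} gives
\[
0\le\bar\mu_\beta\big(\sigma_0\cdot(P^R\sigma)_0\big)-m(\beta)^2\le C\beta^{-1}(1+R)^{1-d/2}.
\]
So $m(\beta)$ is continuous. As $\beta\to\infty$ it tends to $1$, and then $q(\beta)\le1-m(\beta)^2\to0$. For $\beta_*<\infty$, a limit point of $\mu^+_\beta$ as $\beta\to\beta_*$ is a mixture of the $\la\cdot\ra_\psi$ with mean spin $me_1$. It therefore equals $\mu^+_{\beta_*}$.
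\end{proof}

\begin{lemma}\label{L:m2}
If $\beta_*<\infty$, then $0<m_2<m^2$.
\end{lemma}
\begin{proof}
Let $\mu^\circ$ be $\mu^+=\mu^+_{\beta_*}$ with the edges at the origin removed. Let $\nu$ be either $\mu^+$ on $\Z^d$ or $\mu^\circ$ on $\Z^d\setminus\{0\}$. For a finite connected subgraph $S$, put $W=\exp(\beta_*\sum_{xy\in S}\sigma_x\cdot\sigma_y)$. The measure $\nu/W$ is ferromagnetic, so its Fourier coefficients are nonnegative. Those of $W$ are positive at all frequencies $k\in\Z^S$ with $\sum k_x=0$, and vanish at the others. By convolution, whether $\nu(e^{ik\cdot\theta})>0$ depends only on $\sum k_x$.

By ergodicity, $\mu^+(e^{i(\theta_0+\theta_x)})>0$ for some $x$. Hence $m_2>0$. The state $\mu^\circ$ has a bounded density with respect to $\mu^+$, so ergodicity also gives $\mu^\circ(e^{i\theta_x})>0$ for some $x\ne0$. Hence $\mu^\circ(u_y)>0$ for each neighbor $y$ of $0$.

Now rotate by $\pi/4$ and take two replicas, to which Lemma \ref{L:cone} applies. Then
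\[
m^2-m_2=-2\Cov_{\pi/4}(u_0,v_0)=\la X_0^2X_0^4\ra .
\]
Expand the weight $\exp(\frac{\beta_*}2\sum_{y\sim0}\sum_iX_0^iX_y^i)$ of the edges at the origin. All terms are nonnegative. Keep only the term $X_0^1X_y^1X_0^3X_y^3$. Writing $\la\cdot\ra^\circ$ for two replicas of the rotated $\mu^\circ$, we get
\[
\la X_0^2X_0^4\ra\ge c\,\la X_0^1X_0^2X_0^3X_0^4\ra^\circ\,\la X^1_yX^3_y\ra^\circ\ge c\,\la(u_0^2-u_0'^2)^2\ra^\circ\,\mu^\circ(u_y)^2>0.\qedhere
\]
\end{proof}

We have $\la v_0^2\ra_\psi=q+m_2\sin^2\psi$ and $\la v_0\ra_\psi=m\sin\psi$. So for $\beta_*<\infty$,
\begin{equation}\label{E:chi}
\beta_*\Var_\psi(v_0)=\chi_0-\chi_1\la v_0^2\ra_\psi,\qquad\chi_1=\beta_*\frac{m^2-m_2}{m_2}>0,\quad\chi_0=(\beta_*+\chi_1)q .
\end{equation}
For $\beta_*=\infty$ we set $\chi_0=\chi_1=(-\Delta)^{-1}(0,0)$.

\begin{lemma}[Local Equilibrium]\label{L:LE}
Let $f$ be a continuous local function with $\max_\psi\la f\ra_\psi<0$, and let $f_x$ be its translates. There is $t>0$ with the following property. For $\beta$ near $\beta_*$ and every large cube $Q$, the pure measure in $Q$ with any boundary condition satisfies
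\[
\Big\la\exp\Big(\beta t\sum\nolimits'f_x\Big)\Big\ra\le1 .
\]
The sum runs over those $x$ for which $f_x$ depends only on spins in $Q$.
\end{lemma}
\begin{proof}
Let $\beta_*<\infty$. Perturb the interaction by $tf$. The right derivative of the pressure at $t=0$ is $\beta_*$ times the maximum of $\nu(f)$ over translation invariant Gibbs states $\nu$ \cite[Ch.~15--16]{Ge}. By Lemma \ref{L:states} it is negative. So a small $t>0$ strictly lowers the pressure, also for $\beta$ near $\beta_*$. Finite volume pressures converge uniformly in the boundary condition, and the claim follows.

Let $\beta_*=\infty$. By compactness, $f\le-\delta+C_f\sum|\nabla_e\sigma|^2$ for some $\delta>0$, with the sum over a fixed cube. For small $t$, the gradient terms in $t\sum'f_x$ are dominated by the energy $\frac12\sum|\nabla_e\sigma|^2$. Bound the partition function below by keeping all spins within $\beta^{-1/2}$ of $e_1$. The expectation is then at most $\exp(-\beta t\delta|Q|+C|Q|\log\beta+C_f\beta|\partial Q|)$, which is at most $1$.
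\end{proof}

\section{A Harnack Inequality}\label{S:H}

Consider a measure with weight $\exp(\beta\sum\sigma_x\cdot\sigma_y+\sum\Psi_x(v_x))$, defined either on a torus or on a finite set with a boundary condition $\sigma^0\cdot e_1\ge0$. Call it \emph{admissible in a cube} $W$ if its domain contains $W$ and $\Psi_x=0$ for $x\in W$.

\begin{theorem}\label{T:H}
Let $\beta>0$, and let $Q$ be a cube of side $n\ge2$. Take two measures admissible in $5Q$, and condition each on arbitrary values of $v$ off $5Q$. Call the results $\nu$ and $\nu'$. Then for every function $F\ge0$ of $(v_x)_{x\in Q}$,
\[
\nu(F)\le e^{C\beta n^{d-2}}\nu'(F),
\]
where $C$ depends only on $d$.
\end{theorem}

\subsection{Monotonicity}
A \emph{system} on a finite set $S$ is a pair of Ising models, with spins $s,t$ and couplings $J^u,J^v$. Their vertex sets contain $S$ and possibly extra vertices, at which we put $a=b=1$. Given positive functions $r_x$, the system assigns to $\varphi\in[0,\pi/2]^S$ the weight
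\[
Z^u(a)Z^v(b)\prod_{x\in S}r_x(\varphi_x),\qquad Z^u(a)=\sum_se^{\sum J^u_{xy}a_xa_ys_xs_y},\quad Z^v(b)=\sum_te^{\sum J^v_{xy}b_xb_yt_xt_y}.
\]
Let $Z(J)$ be its total mass. An infinite coupling between extra vertices stands for the constraint that their signs agree, and is handled by a limit. Write $J'\succ J$ if $J'^u\ge J^u\ge0$ and $|J'^v|\le J^v$.

\begin{lemma}\label{L:M}
\textup{(a)} If $J'\succ J$, increasing functions of $\varphi$ have at least as large a mean under $J'$ as under $J$.

\textup{(b)} Let $J^1\succ J$ and $J^2\succ J$ differ from $J$ on disjoint sets of edges, and suppose $J^1\ge0$. Let $J^{12}$ be obtained by making both changes. Then $Z(J^{12})/Z(J^1)\ge Z(J^2)/Z(J)$.
\end{lemma}
\begin{proof}
For $J\ge0$, Griffiths' inequalities give $\partial_{a_x}\partial_{a_y}\log Z^u\ge0$ and $\partial_{b_x}\partial_{b_y}\log Z^v\ge0$ when $x\ne y$. So the weight satisfies the FKG lattice condition, as observed in \cite{Ch}. Let $G$ be the ratio of the weights of $J'$ and $J$. By Griffiths' inequalities, $\partial_{a_x}\log G\ge0$ and $\partial_{b_x}\log G\le0$. So $G$ is increasing, and the FKG inequality gives (a).

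For (b), let $G$ be the ratio of the weights of $J^2$ and $J$, and let $G^1$ be that of $J^{12}$ and $J^1$. Differentiating in the couplings changed by $J^1$, the same inequalities give $G^1\ge G$. By (a), the mean of $G^1$ under $J^1$ is at least the mean of $G$ under $J$. This is (b).
\end{proof}

Take a measure of the form above, with $\Psi_x$ even for $x\in S$, and condition on $v$ off $S$. The law of $\varphi$ in $S$ is then that of a system. In the $s$-model, the extra vertices are the sites off $S$, with the fixed boundary spins merged into one. Their moduli are absorbed into the couplings, which remain nonnegative. The $t$-model has one extra vertex, and each edge $xy$ leaving $S$ joins $x$ to it with coupling $\beta v_y$. Setting $J^u=0$ and $J^v=\beta$ on the edges leaving $S$ gives the boundary condition $e_2$. Therefore
\begin{equation}\label{E:dom}
\text{every such conditional law of $\varphi$ dominates the law with boundary condition $e_2$.}
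\end{equation}
This remains true if we also condition on $\varphi$ in part of $S$.

\subsection{Proof of Theorem \ref{T:H}}
\emph{Step 1: rotation.} Consider the pure model in a cubic annulus whose width and diameter are comparable to $n$. Fix arbitrary spins on the outer side and the constant angle $\psi$ on the inner side. Let $Z(\psi)$ be the partition function. Choose $f$ equal to $1$ on the inner side and $0$ on the outer side, with $\|\nabla f\|^2\le Cn^{d-2}$. The substitution $\theta\mapsto\theta+\delta f$ and Jensen's inequality give
\[
\log Z(\psi+\delta)-\log Z(\psi)\ge\delta\,\ell(\psi)-\tfrac12\beta\delta^2\|\nabla f\|^2
\]
for all $\delta$, where $\ell(\psi)$ does not depend on $\delta$. At a maximizing $\psi$ we must have $\ell(\psi)=0$. Hence
\begin{equation}\label{E:rot}
\max_\psi Z(\psi)\le e^{C\beta n^{d-2}}\min_\psi Z(\psi).
\end{equation}

\emph{Step 2: moduli and bonds.} Open each edge $xy\subset3Q$ with probability $1-e^{-2\beta(v_xv_y)_+}$, and call these bonds $\omega^v$. Let $\bb$ denote the couplings on the edges leaving $5Q$ that define $\nu$. Let $\bb_0$ denote those of the boundary condition $e_2$.

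Under $\nu$, the density of $(\varphi,\omega^v)|_{3Q}$ is proportional to a factor not involving $\bb$, times the mass $Z(\bb,\zeta)$ of a system on $5Q\setminus3Q$. In this system the sites of $3Q$ are extra vertices of both models, and $\zeta$ lists the couplings on the edges meeting $3Q$. On an edge entering $3Q$ at $y$ they are $J^u=\beta a_y$ and $J^v=\beta b_y$. On an edge $xy\subset3Q$ they are $J^u=\beta a_xa_y$, and $J^v=\infty$ or $0$ according as the edge is open or closed.

Let $\zeta_1$ have $J^v=0$, with $J^u=\beta$ on entering edges and $J^u=\infty$ inside $3Q$. Let $\zeta_2$ be the same with $u$ and $v$ exchanged. Then $\zeta_1\succ\zeta\succ\zeta_2$, and all three are nonnegative. By Lemma \ref{L:M}(b), the ratio $r(\zeta)=Z(\bb,\zeta)/Z(\bb_0,\zeta)$ satisfies
\[
r(\zeta_2)\le r(\zeta)\le r(\zeta_1).
\]
Up to a common constant, $Z(\bb,\zeta_i)$ is the sum of the partition functions with $\sigma\equiv e_i$ and $\sigma\equiv-e_i$ on $3Q$, summed with positive weights over the signs $s$ off $5Q$. By \eqref{E:rot}, $r(\zeta_1)\le e^{C\beta n^{d-2}}r(\zeta_2)$. So the laws of $(\varphi,\omega^v)|_{3Q}$ under $\nu$ and under $\la\cdot\ra_{5Q}^{e_2}$ agree up to a factor $e^{\pm C\beta n^{d-2}}$. The same holds for $\nu'$.

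\emph{Step 3: disconnection.} Let $\OO$ be the event that no $\omega^v$-open path joins $Q$ to the inner boundary of $3Q$. Let $S$ be the set of sites strictly between the two. Condition on $v$ off $S$ and on $\varphi$ in $S$. The bonds meeting $S$ then have the wired FK law, conditioned on the decreasing event that no open path joins boundary sites of opposite sign. They are dominated by the wired FK law with $b=1$ off $S$. So the conditional probability of $\OO$ is at least
\[
Z^v_{+-}(b)/Z^v_{++}(b),
\]
where the subscripts give the signs $t$ on the two sides of $S$. This ratio is an increasing function of $\varphi$. By \eqref{E:dom} its conditional mean is at least its mean under the boundary condition $e_2$. That mean is the partition function of $S$ with spins $e_2$ and $-e_2$ on the two sides, divided by the one with $e_2$ on both. By \eqref{E:rot},
\[
\nu(\OO\mid v|_Q)\ge e^{-C\beta n^{d-2}}.
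\]

\emph{Step 4.} Given $(\varphi,\omega^v)|_{3Q}$ and $\OO$, the clusters meeting $Q$ carry independent fair signs $t$, whatever the boundary condition. So Step 2 applies to $F\one_\OO$, and
\[
\nu(F)\le e^{C\beta n^{d-2}}\nu(F\one_\OO)\le e^{2C\beta n^{d-2}}\nu'(F\one_\OO)\le e^{2C\beta n^{d-2}}\nu'(F).\qquad\square
\]

\section{Estimates on the Disorder}\label{S:rand}

Let $\MM$ be the family of measures in $\Lambda$, with boundary condition $\sigma^0$, whose weight is
\[
\exp\beta\Big(\sum\sigma_x\cdot\sigma_y+\sum_x\big(\tau_x\eps\alpha_xv_x-\kappa_xv_x^2\big)\Big).
\]
Here $\tau_x\in[0,1]$ is constant on blocks and $|\kappa_x|\le\chi_1\eps^2$. For $\lambda\in\MM$ and a finite set $A$ of blocks, $\lambda^A$ is obtained by setting $\tau=\kappa=0$ on $A$. Let $A^+$ be the set of blocks in $\bigcup_{z\in A}5Q_z$.

Suppose that $5Q_z\subset\Lambda$ for $z\in A$, and that $F_z$ depends only on $v|_{Q_z}$. Then for every probability measure $\nu$,
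\begin{equation}\label{E:transfer}
\sum_{z\in A}\nu(F_z)\le5^dH(\nu|\lambda^{A^+})+\sum_{z\in A}\big(C\beta L^{d-2}+\log\muT(e^{F_z})\big).
\end{equation}
To see this, split $A$ into $5^d$ classes with disjoint cubes $5Q_z$. In each class use the entropy inequality, and then Theorem \ref{T:H} one cube at a time.

\subsection{An A Priori Bound}
We measure the disorder near $A$ by
\begin{gather*}
\NN(A)=\sum_{z\in A}\sum_{z'\in L\Z^d}e^{-|z-z'|/L}\,n(z'),\\
n(z)=L^{d-2}+\eps^2\big(\alpha,(L^{-2}-\Delta_{Q_z})^{-1}\alpha\big)+L^d\one\{5Q_z\not\subset\Lambda\}.
\end{gather*}
Note that $\NN(A^+)\le C\NN(A)$. The random part of $\NN(A)$ is a Gaussian quadratic form. Its norm is at most $C$, and by \eqref{E:spec} its trace is at most $CL^{d-2}|A|$. If $A$ is at distance at least $L^2/2$ from $\Lambda^c$, the last term of $n$ is negligible, and so
\begin{equation}\label{E:tail}
\E\,e^{\NN(A)/C}\le e^{CL^{d-2}|A|}.
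\end{equation}
In particular $\NN(A)\le C_0L^{d-2}|A|$ except with probability $e^{-L^{d-2}|A|}$, where $C_0=C_0(d)$. By Jensen's inequality the same holds for any conditional expectation of $\NN(A)$.

\begin{proposition}\label{P:apriori}
For every $\lambda\in\MM$, every probability measure $\nu$, every finite $A$ and every function $0\le F\le1$,
\begin{align}
\sum_{z\in A}\EE_{Q_z}(\nu(v))&\le C\big(\beta^{-1}H(\nu|\lambda)+\NN(A)\big),\label{E:A1}\\
H(\nu|\lambda^A)&\le C\big(H(\nu|\lambda)+\beta\NN(A)\big),\label{E:A2}\\
\lambda(F)&\le\lambda^A(F)^{1/C}e^{\beta\NN(A)}.\label{E:A3}
\end{align}
\end{proposition}
\begin{proof}
Fix $\alpha$. Let $\Gamma\ge1$ be the best constant in \eqref{E:A1} over all $\lambda,\nu,A$. It is finite, since the left side is at most $4dL^d|A|$. Let $Y$ be the sum of $\tau_x\eps\alpha_xv_x-\kappa_xv_x^2$ over the sites in the blocks of $A$. By Jensen's inequality,
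\[
H(\nu|\lambda^A)\le H(\nu|\lambda)+\beta\big(\nu(Y)-\lambda^A(Y)\big).
\]
By Cauchy--Schwarz and $|v|\le1$,
\[
|\nu(Y)|\le\NN(A)^{1/2}\Big(\sum_{z\in A}\big(\EE_{Q_z}(\nu(v))+L^{d-2}\big)\Big)^{1/2}+C\NN(A)\le C\sqrt\Gamma\,\big(\beta^{-1}H(\nu|\lambda)+\NN(A)\big).
\]
Since $\lambda^A\in\MM$, the same argument gives $|\lambda^A(Y)|\le C\sqrt\Gamma\,\NN(A)$. So \eqref{E:A2} holds with the constant $C\sqrt\Gamma$.

Now apply \eqref{E:transfer} to $F_z=\beta\sum_{e\subset Q_z}\nabla_e\nu(v)\,\nabla_ev$, and use \eqref{E:GD}. For the blocks with $5Q_z\not\subset\Lambda$ use the trivial bound instead. We get
\[
\sum_{z\in A}\EE_{Q_z}(\nu(v))\le C\big(\beta^{-1}H(\nu|\lambda^{A^+})+\NN(A)\big)\le C\sqrt\Gamma\,\big(\beta^{-1}H(\nu|\lambda)+\NN(A)\big).
\]
Thus $\Gamma\le C\sqrt\Gamma$, which proves \eqref{E:A1} and \eqref{E:A2}.

For \eqref{E:A3}, take $\nu=F\lambda/\lambda(F)$, so that $H(\nu|\lambda)=\nu(\log F)-\log\lambda(F)$. The entropy inequality gives $-\log\lambda^A(F)\le H(\nu|\lambda^A)-\nu(\log F)$. Insert \eqref{E:A2} and use $\log F\le0$.
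\end{proof}

\subsection{The Effective Anisotropy}
Let $A$ be a finite set of blocks at distance at least $L^2/2$ from $\Lambda^c$, with union $\Omega$. Fix the disorder off $\Omega$, and let $\E_\Omega$ denote the average over the disorder in $\Omega$.

\begin{proposition}\label{P:LR}
Let $\delta>0$. Suppose that $\E_\Omega\NN(A)\le C_0L^{d-2}|A|$. Let $\nu\in\MM$ have nonrandom parameters, with $\tau_x=\tau$ on $\Omega$. Then near $(\beta_*,0)$,
\[
\Big|\E_\Omega\sum_{x\in\Omega}\Big(\alpha_x\nu(v_x)-\tau\eps\big(\chi_0-\chi_1\nu(v_x^2)\big)\Big)\Big|\le\delta\eps|\Omega| .
\]
\end{proposition}
\begin{proof}
Proposition \ref{P:apriori} with $\lambda=\nu$ gives
\begin{equation}\label{E:size}
\E_\Omega\sum_{z\in A}\EE_{Q_z}(\nu(v))\le C\eps^2|\Omega|,\qquad\E_\Omega H(\nu|\nu^{A^+})\le C\beta\eps^2|\Omega| .
\end{equation}
Fix a large integer $R$. Write $[X]=|\Omega|^{-1}\E_\Omega\sum X_x$, where the sum is over the sites of $\Omega$ at distance more than $R+1$ from the complement of their block. The omitted sites form a fraction $O(R/L)$. Put $G=(4d)^{-1}\sum_{j<R}P^j$ and $g=G\alpha$, and define $G_Q$ in the same way from $P_Q$. In each block $Q$,
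\[
\alpha=-\Delta_QG_Q\alpha+P_Q^R\alpha .
\]
Pair this with $\nu(v)$. By \eqref{E:spec}, $\E(P_Q^R\alpha,(L^{-2}-\Delta_Q)^{-1}P_Q^R\alpha)\le L^2+CL^dR^{1-d/2}$. So Cauchy--Schwarz and \eqref{E:size} bound the contribution of $P_Q^R\alpha$. They also bound the contribution of the omitted sites to $\sum(G_Q\alpha)(-\Delta_Q\nu(v))$. The result is
\begin{equation}\label{E:high}
|\Omega|^{-1}\E_\Omega\sum_{x\in\Omega}\alpha_x\nu(v_x)=[\,g\,\nu(-\Delta v)\,]+O(\eps R^{(2-d)/4})+o(\eps).
\end{equation}
The same estimate with $R=0$, and Gaussian integration by parts, give
\begin{equation}\label{E:var}
\beta\tau\eps\,\E_\Omega\sum_{x\in\Omega}\Var_\nu(v_x)=\E_\Omega\sum_{x\in\Omega}\alpha_x\nu(v_x)\le C\eps|\Omega| .
\end{equation}
It remains to evaluate $[\,g\,\nu(-\Delta v)\,]$.

\smallskip\noindent\textbf{Case 1:} $\beta_*<\infty$. Integration by parts and \eqref{E:size} give
\[
[\,g\,\nu(-\Delta v)\,]=\beta\tau\eps\,[\Cov_\nu(Gv,-\Delta v)]=\beta\tau\eps\,[\nu(Gv\cdot(-\Delta v))]+o(\eps).
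\]
Let $f=\beta_*(Gv)_0(-\Delta v)_0-\chi_0+\chi_1v_0^2$. By \eqref{E:chi}, $\la f\ra_\psi=-\beta_*\Cov_\psi(v_0,(P^Rv)_0)$. By ergodicity this is less than $\delta/2$ in modulus, for all $\psi$, once $R$ is large. Apply Lemma \ref{L:LE} to $\pm f-\delta/2$ in each block, under $\nu^{A^+}$. The entropy inequality and \eqref{E:size} then give $|[\nu(f_x)]|\le\delta/2+o(1)$. With \eqref{E:high}, this proves the claim.

\smallskip\noindent\textbf{Case 2:} $\beta_*=\infty$. Put $U_x=\frac12\sum_{y\sim x}|\sigma_x-\sigma_y|^2$. We first show that
\begin{equation}\label{E:energy}
[\nu(U)]\le C(\beta^{-1}+\eps^2),\qquad[\beta\nu(U^2)]\le C(\beta^{-1/2}+\beta\eps^2).
\end{equation}
For an edge $e=xy$, write
\[
|\sigma_x-\sigma_y|^2=\tilde U_e+4a_xa_y\one\{s_x\ne s_y\},\qquad\tilde U_e=(a_x-a_y)^2+(v_x-v_y)^2 .
\]
Given $v$, Griffiths' inequality bounds the probability of $s_x\ne s_y$ by $e^{-2\beta a_xa_y}$. So the last term has first moment at most $C/\beta$ and second moment at most $C/\beta^2$. The term $\tilde U_e$ depends only on $v$. For $r\ge0$ let $\Phi(y)=\frac y8\one\{y>r\}$, so that $e^{\Phi(y)}\le1+e^{-r/8}e^{y/4}$. Expanding the product over the edges of a block and using \eqref{E:GD2},
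\[
\log\muT\Big(\exp\sum_{e\subset Q_z}\Phi(\beta\tilde U_e)\Big)\le CL^de^{-r/8}.
\]
By \eqref{E:transfer} and \eqref{E:size}, the mean of $\beta\tilde U_e\one\{\beta\tilde U_e>r\}$ over the edges inside blocks is at most $C(e^{-r/8}+\beta\eps^2)$. Taking $r=0$ and $r=\beta^{1/4}$, and using $\tilde U_e\le4$, we obtain \eqref{E:energy}.

Next, integrate $\partial_{\theta_x}(\cos\theta_x\times\text{weight})$ over the circle. Since
\[
\cos\theta_x\sum_{y\sim x}\sin(\theta_x-\theta_y)=-\Delta v_x-v_xU_x,
\]
this gives the Ward identity
\begin{equation}\label{E:Ward}
\nu(-\Delta v_x)=\tau\eps\alpha_x\,\nu(1-v_x^2)+\nu\big(v_x(U_x-\beta^{-1})\big)-2\kappa_x\,\nu\big(v_x(1-v_x^2)\big).
\end{equation}
Multiply by $g_x$ and apply $[\,\cdot\,]$. The third term is at most $C_R\eps^2$.

The second term is $o(\eps)$. If $\beta\ge\eps^{-3/2}$, truncate $g_x$ at $|\log\eps|$ and use the first bound in \eqref{E:energy}. If $\beta\le\eps^{-3/2}$, integrate by parts and use \eqref{E:var} and the second bound in \eqref{E:energy}:
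\[
\beta\tau\eps\,\big|[\Cov_\nu(Gv,\,v(U-\beta^{-1}))]\big|\le C_R\,\eps\,\big([\beta\nu(U^2)]+\beta^{-1}\big)^{1/2}=o(\eps).
\]

In the first term we may replace $g_x\alpha_x$ by its mean $G(0,0)$, at a cost $o(\eps)$. Indeed, the centered variables have a covariance matrix of norm at most $C_R$. In each block split $f=\nu(1-v^2)$ as $P_Q^Sf+(1-P_Q^S)f$, and note that $\|(1-P_Q^S)f\|^2\le S\EE_Q(f)$. By \eqref{E:spec} and the bound on $\tilde U_e$,
\[
\big|[(g\alpha-G(0,0))f]\big|\le C_R\big(S^{-d/4}+L^{-d/2}+S^{1/2}(\beta^{-1}+\eps^2)^{1/2}\big).
\]
As $S$ is arbitrary, this is $o(1)$. Finally, $G(0,0)\to\chi_0=\chi_1$ as $R\to\infty$. With \eqref{E:high}, this proves the claim.
\end{proof}

\section{Proof of the Peierls Estimate}\label{S:Peierls}

We treat $i=3,2,1$ in this order. The parameter $\eta$ is fixed in the case $i=2$. By passing to a subset of $A$ of positive density, we may assume that the cubes $KQ_z$, $z\in A$, are disjoint, for any fixed odd $K$.

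\subsection{Excess Magnetization}
By ergodicity, $f=\|(P^R\sigma)_0\|_2-m-\xi/2$ satisfies the hypothesis of Lemma \ref{L:LE} for large $R$. On $\BB^3_z$, the sum of its translates in $Q_z$ is at least $\xi L^d/4$. Hence $\mu^A(\bigcap_z\BB_z^3)\le e^{-c\beta L^d|A|}$. Now \eqref{E:A3} and \eqref{E:tail} give \eqref{E:P} for $i=3$.

\subsection{Absence of Thin Walls}
Let $D=3Q_0$ and $\mathcal W=\FF_0\cap\{|u(D)|\le m-\xi/2\}$. On $\mathcal W$ the local magnetization is close to $\pm me_1$ at most sites, yet both signs occur. This forces an abrupt wall, which is expensive.

\begin{lemma}\label{L:wall}
For every $\Theta\ge1$ there is $\eta>0$ such that $\muT(\mathcal W)\le e^{-\Theta\beta L^{d-2}}$ near $(\beta_*,0)$.
\end{lemma}
\begin{proof}
Suppose not. Then $\nu=\muT(\cdot\mid\mathcal W)$ has $H(\nu|\muT)\le\Theta\beta L^{d-2}$. Let $n=3L$ and $\lambda_*=N^2/n^2$. Let $\Pi$ be the projection onto the eigenvalues $\lambda_j\le\lambda_*$ of $-\Delta_D$, and put $w=\Pi P_D^Ru$. Note that $w(D)=u(D)$.

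Apply the entropy inequality and \eqref{E:GD2} to the normalized gradients of the nonconstant eigenfunctions. Take first $\rho_j=\one\{\lambda_j\le\lambda_*\}$, and then $\rho_j=\lambda_*p_j^{2R}\lambda_j^{-1}\one\{\lambda_j>\lambda_*\}$. By \eqref{E:spec}, for large $L$,
\begin{equation}\label{E:w}
\nu(\EE_D(w))\le C\Theta n^{d-2},\qquad\nu\big(\|P_D^Ru-w\|^2\big)\le C|D|\big(\Theta N^{-2}+R^{1-d/2}\big).
\end{equation}
As $R\to\infty$, uniformly in $\psi$,
\[
\big\la(|(P^Ru)_0|-m)^2\big\ra_\psi\to m^2(1-|\cos\psi|)^2\le m^2\sin^2\psi=\frac{m^2}{m_2}\big(\la v_0^2\ra_\psi-q\big).
\]
So for large $R$, Lemma \ref{L:LE} applies to $(|(P^Ru)_0|-m)^2-\frac{m^2}{m_2}(v_0^2-q)-\eta$. The entropy of $\nu$ is $o(\beta|D|)$, and $\FF_0$ holds $\nu$-almost surely. With \eqref{E:w} we conclude that
\[
\nu\Big(\frac1{|D|}\sum_{x\in D}(|w_x|-m)^2\Big)\le\vartheta:=C\big(\Theta N^{-2}+R^{1-d/2}+\eta\big).
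\]

We now use the device of Modica and Mortola \cite{MM}. Let $\Phi(y)=\int_0^y\big||r|-m\big|\,dr$. Then $(y-y')^2\le8|\Phi(y)-\Phi(y')|$. For an edge $e\ni x$ we also have $|\nabla_e\Phi(w)|\le(||w_x|-m|+|\nabla_ew|)\,|\nabla_ew|$. The $\ell^1$ Poincar\'e inequality, Cauchy--Schwarz and \eqref{E:w} give
\[
\nu\Big(\frac1{|D|}\sum_{x\in D}(w_x-w(D))^2\Big)\le\frac{Cn}{|D|}\,\nu\Big(\sum_{e\subset D}|\nabla_e\Phi(w)|\Big)\le C\sqrt{\vartheta\Theta}+\frac{C\Theta}n .
\]
Hence $\nu((|u(D)|-m)^2)\le C(\vartheta+\sqrt{\vartheta\Theta}+\Theta/n)$. Choose $N$ large, $\eta$ small and then $R$ large. The right side is then below $\xi^2/4$, which contradicts the definition of $\mathcal W$.
\end{proof}

Let $W_z=15Q_z$. Consider the \emph{free} FK model on $W_z$ with couplings $\beta a_xa_y$. Let $p_z$ be the probability that none of its clusters has mass at least $m-\xi$ in $3Q_z$. This is a decreasing function of $\varphi$. Given $v$, the bonds in the disjoint cubes $W_z$ dominate independent free FK models. Therefore
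\[
\mu\Big(\bigcap_{z\in A}\BB_z^2\Big)\le\mu\Big(\prod_{z\in A}p_z\one_{\FF_z}\Big).
\]
Let $A^*$ be the set of blocks in $\bigcup_zW_z$. We bound one factor under $\mu^{A^*}$, conditionally on $v$ off $W_z$. To lighten the notation take $z=0$ and write $W=W_0=5D$.

First condition also on $\varphi|_D$. By \eqref{E:dom}, the conditional mean of $p_0$ is at most $\la p_0\mid\varphi|_D\ra_W^{e_2}$. This and $\one_{\FF_0}$ are functions of $v|_D$. So Theorem \ref{T:H} bounds the mean of the factor by
\[
e^{C\beta L^{d-2}}\la p_0\one_{\FF_0}\ra_W^{e_2}.
\]

Under $\la\cdot\ra_W^{e_2}$ the bonds are free and all clusters have fair signs. Suppose that all masses in $D$ are below $m-\xi$. At most $16\xi^{-2}$ of them exceed $\xi^2/16$, and these can be signed so that their sum has modulus below $m-\xi$. The signed sum of the others has variance at most $\xi^2/16$. By Chebyshev's inequality,
\[
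\la p_0\one_{\FF_0}\ra_W^{e_2}\le C_\xi\,\la\one_{\mathcal W}\ra_W^{e_2}.
\]
The event $\mathcal W$ depends only on $u|_D$. Theorem \ref{T:H}, with $u$ and $v$ exchanged, gives $\la\one_{\mathcal W}\ra_W^{e_2}\le e^{C\beta L^{d-2}}\muT(\mathcal W)$.

Combining these bounds with Lemma \ref{L:wall}, one cube at a time,
\[
\mu^{A^*}\Big(\prod_{z\in A}p_z\one_{\FF_z}\Big)\le e^{-(\Theta-C)\beta L^{d-2}|A|}.
\]
Take $\Theta$ large, and let $\eta$ be given by Lemma \ref{L:wall}. Then \eqref{E:A3} and \eqref{E:tail} give \eqref{E:P} for $i=2$.

\subsection{Orientation}
Let $\kappa=\chi_1\eps^2/2$, and let $K$ be a large odd integer. Put
\[
\Omega=\bigcup_{z\in A}KQ_z,\qquad V=\bigcup_{z\in A}3Q_z,\qquad X=\sum_{x\in V}v_x^2 .
\]
Let $\hat\mu\in\MM$ agree with $\mu$ off $\Omega$, and have $\tau_x=0$ and $\kappa_x=\kappa$ on $\Omega$.

\begin{lemma}\label{L:ref}
If $K$ is large in terms of $\eta$, then $\log\hat\mu(e^{\beta\kappa X/2})\le\frac12\beta\kappa(q+\eta/4)|V|$ near $(\beta_*,0)$.
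\end{lemma}
\begin{proof}
The function $e^{\beta\kappa X/2}$ is decreasing. By \eqref{E:dom}, it suffices to treat one cube $KQ_z$ with boundary condition $e_2$. By convexity, the logarithm is at most $\frac12\beta\kappa$ times the mean of $X$ in the tilted measure, which has anisotropy at least $\kappa/2$ everywhere. So we must show that $v_x^2$ has mean at most $q+\eta/4$ in this measure, for $x\in3Q_z$.

Let $Q$ be a cube of side $n=\lfloor KL/20\rfloor$. Let $\nu$ be $\la\cdot\ra_{5Q}^{e_2}$ tilted by $e^{-\beta\kappa Y/2}$, where $Y=\sum_{y\in Q}v_y^2$. For each $y\in Q$, the translate of $5Q$ that takes $y$ to $x$ lies in $KQ_z$. By \eqref{E:dom} and the FKG inequality, the mean of $v_x^2$ is at most $\nu(v_y^2)$. It is therefore at most $\nu(Y)/n^d$. Convexity, Theorem \ref{T:H} and Jensen's inequality give
\[
-\tfrac12\beta\kappa\,\nu(Y)\ge\log\la e^{-\beta\kappa Y/2}\ra_{5Q}^{e_2}\ge-C\beta n^{d-2}-\tfrac12\beta\kappa\,\la Y\ra_{5Q}^{e_1}.
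\]
By Ginibre's inequality, $\la v_y^2\ra^{e_1}_{5Q}\le q(\beta)$. Hence $\nu(Y)/n^d\le q(\beta)+C/K^2$. Finally $q(\beta)\to q$ by Lemma \ref{L:states}.
\end{proof}

Except with probability $e^{-L^{d-2}|A|}$, the disorder off $\Omega$ satisfies the hypothesis of Proposition \ref{P:LR} for the blocks of $\Omega$. Fix such a disorder. For $j\in\{0,1\}$ and $\tau\in[0,1]$, consider the measure $\nu\in\MM$ that agrees with $\mu$ off $\Omega$ and has
\[
\tau_x=\tau,\qquad\kappa_x=(1-\tau^2)\kappa-\tfrac12j\kappa\one_V(x)\qquad(x\in\Omega).
\]
Let $Z_j(\tau)$ be its partition function. Since $2\kappa=\chi_1\eps^2$, Proposition \ref{P:LR} gives
\[
\frac d{d\tau}\E_\Omega\log Z_j(\tau)=\beta\,\E_\Omega\sum_{x\in\Omega}\big(\eps\alpha_x\nu(v_x)+2\tau\kappa\,\nu(v_x^2)\big)=\beta\tau\eps^2\chi_0|\Omega|+\text{error},
\]
with an error of modulus at most $\delta\beta\eps^2|\Omega|$. The main term does not depend on $j$. Let
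\[
I=\log\mu(e^{\beta\kappa X/2})=\log Z_1(1)-\log Z_0(1).
\]
Integrate in $\tau$, use Lemma \ref{L:ref}, and take $\delta$ small in terms of $\eta$ and $K$. This gives
\[
\E_\Omega I\le\log\hat\mu(e^{\beta\kappa X/2})+2\delta\beta\eps^2|\Omega|\le\tfrac12\beta\kappa(q+\eta/2)|V| .
\]
As a function of $(\alpha_x)_{x\in\Omega}$, $I$ is Lipschitz with constant $2\beta\eps|\Omega|^{1/2}$. By Gaussian concentration, $I\le\frac12\beta\kappa(q+3\eta/4)|V|$ except with probability $e^{-c\eps^2|V|}$. On $\bigcap_z\BB_z^1$ we have $X>(q+\eta)|V|$. So Markov's inequality gives
\[
\mu\Big(\bigcap_{z\in A}\BB^1_z\Big)\le e^{-\beta\kappa\eta|V|/8}.
\]
Since $\eps^2|V|\ge L^{d-2}|A|$, this is \eqref{E:P} for $i=1$. The proof of Lemma \ref{L:P} is complete. \hfill$\square$

\end{document}
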